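\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\diam}{diam}

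\begin{document}

\title{Noise sensitivity of minimal spanning trees in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give the edges of $\Z^d$ independent uniform weights, and resample each weight
with probability $\epsilon$. The minimal spanning tree retains all but an
$O(\epsilon)$ fraction of its edges. Does it retain its shape? For the complete
graph, Israeli and Peled showed that it does not.

We prove that the same is true in every dimension $d\geq 2$, with a polynomial
rate. In a wired box of radius $n$, any bounded observable of the tree that is
Lipschitz at scale $a$ has covariance at most $Ca^{-c}\epsilon^{-2}$ with its
noisy version. Hence, already when $\epsilon$ is a small negative power of $n$,
the trees before and after the noise are independent in any
Gromov--Hausdorff--Prokhorov limit.

We also treat arbitrary bounded functions of the paths that start at $k$ given
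vertices, in finite or infinite volume. Such a function is noise sensitive if
and only if it is asymptotically independent of the weights near these vertices.
\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Kalai and Schramm~\cite{BKS99} call a function of many independent
inputs \emph{noise sensitive} if its value cannot be predicted once a small
random fraction of the inputs has been replaced. Their main example was the
crossing of a box in critical planar percolation, for which a polynomial rate was
later found by Schramm and Steif~\cite{SS10} and the sharp rate by Garban, Pete
and Schramm~\cite{GPS10}.

Formally, let $U=(U_e)$ be i.i.d.\ uniform variables in $[0,1]$. For
$0<\epsilon<1$, obtain $U^\epsilon$ by replacing each $U_e$, independently with
probability $\epsilon$, by a fresh sample. Put
\[ \stab_\epsilon(f)=\cov\big(f(U),f(U^\epsilon)\big)\,. \]
A uniformly bounded sequence $(f_j)$ is noise sensitive if
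$\stab_\epsilon(f_j)\to0$ for every fixed $\epsilon$.

Now regard $U$ as weights on the edges of a graph, and consider the minimal
spanning tree (MST). Changing one weight exchanges at most one edge of this tree
for another, so on a lattice its local structure is stable under small noise. The
question is whether its large-scale geometry is stable as well.

For the complete graph $K_n$ this was answered by Israeli and Peled~\cite{IP24}.
If $\epsilon\gg n^{-1/3}$, the rescaled trees before and after the noise converge
to two independent copies of the limit constructed in~\cite{ABGM17}. Their proof
builds on the noise sensitivity of critical random graphs~\cite{LP22}, and thereby
on mean-field scaling limits. In the plane, Garban, Pete and
Schramm~\cite{GPS18} constructed the scaling limit of the MST of the triangular
lattice, and Saniee~\cite{San18} proved a splicing theorem aimed at the noise
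sensitivity of invasion percolation. On $\Z^d$ with $d\geq3$ we know of no earlier
result, even for fixed $\epsilon$. Here we answer the question for all $d\geq2$,
without using a scaling limit.

Distances in $\Z^d$ are measured in the $\ell^\infty$ norm. Write
$\Lambda_r=[-r,r]^d\cap\Z^d$ and $V_n=\Lambda_{n-1}$. Let $G_n$ be the wired box,
obtained by gluing all vertices outside $V_n$ into one vertex $\partial$ and
deleting loops, and let $T_n$ be its MST. The \emph{invasion tree} $I_\infty(x)$
is grown from $x$ by repeatedly adding the lightest edge that leaves the current
vertex set. Let $I_n(x)$ be this tree stopped when it first exits $V_n$. This is
Prim's algorithm, so $I_n(x)$ is a subtree of $T_n$ that contains the path from
$x$ to $\partial$. We allow $n=\infty$, with $V_\infty=\Z^d$. The union of all the
trees $I_\infty(x)$ is the minimal spanning forest, and two vertices belong to the
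same component of it exactly when their invasion trees meet~\cite[\S3]{LPS06}. In
either case, $I_n(x)$ and $I_n(y)$ determine the path between $x$ and $y$, if
there is one.

The first step of a path is clearly not noise sensitive. Our first theorem says
that effects of this local kind are the only obstruction.

\begin{maintheorem}\label{thm:1}
For every $d\geq2$ there are $c,C>0$ with the following property. Let
$1\leq n\leq\infty$, let $S\subseteq V_n$ consist of $k$ vertices, and let $f$ be
any measurable function of the trees $(I_n(x))_{x\in S}$ and the weights of their
edges, with $|f|\leq1$. Let $f^\rho$ be the conditional expectation of $f$ given
the weights of the edges that have an endpoint within distance $\rho$ of $S$.
\begin{enumerate}[(i)]
\item\label{it:junta} For all $0<\epsilon<1$ and $\rho\geq1$,
\[ 0\leq\stab_\epsilon(f)-\stab_\epsilon(f^\rho)
   \leq Ck\,\epsilon^{-2}\rho^{-c}\,.\]
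\item\label{it:iff} Fix $k$. A sequence $(f_j)$ of such functions, in which $n$
and $S$ may vary with $j$, is noise sensitive if and only if
$\var(f_j^\rho)\to0$ for every fixed $\rho$.
\end{enumerate}
\end{maintheorem}

No monotonicity, symmetry or continuity is required of $f$. It may, for instance,
indicate that the path from $x$ to $y$ is longer than its median, or that the path
visits a given region, or it may record how four given vertices are paired in the
tree.

For observables of the whole tree the local obstruction disappears. Let
$n<\infty$, and let $\nu$ be the uniform measure on $V_n$. A \emph{measured
subtree} is a pair $(H,\mu)$, where $H$ is a subtree of $G_n$ containing
$\partial$ and $\mu$ is a probability measure on its vertices. A function
$\Phi$ of measured subtrees, with $|\Phi|\leq 1$, is \emph{$a$-Lipschitz} if
$|\Phi(T,\nu)-\Phi(H,\mu)|\leq\eta$ whenever $T\supseteq H$ is a spanning tree and,
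in the graph metric of $T$,
\begin{enumerate}[(a)]
\item every vertex is within distance $\eta a$ of $H$;
\item $\mu$ and $\nu$ have a coupling under which the distance between the two
samples exceeds $\eta a$ with probability at most $\eta$.
\end{enumerate}
One example is $\frac12\tanh((\diam H-m)/a)$, for any $m$, where the diameter is
intrinsic. Another is $\frac12\psi(H/a,\mu)$, where $H/a$ is $H$ with its metric
divided by $a$, and $|\psi|\leq1$ is $1$-Lipschitz for the
Gromov--Hausdorff--Prokhorov (GHP) distance. The definition also allows $\Phi$ to
depend on how the tree is embedded in the lattice.

\begin{maintheorem}\label{thm:2}
For every $d\geq2$ there are $c,C>0$ such that the following hold.
\begin{enumerate}[(i)]
\item\label{it:lip} For all $n<\infty$, $a\geq1$, $0<\epsilon<1$ and every
$a$-Lipschitz $\Phi$,
\[ \stab_\epsilon\big(\Phi(T_n,\nu)\big)\leq C\epsilon^{-2}a^{-c}\,.\]
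\item\label{it:ghp} Let $\epsilon=\epsilon(n)\geq n^{-c/3}$, and let
$T_n^\epsilon$ be the MST for the weights $U^\epsilon$. Suppose that, for some
$a_n>0$, the spaces $(T_n/a_n,\nu)$ converge in distribution in the GHP topology
along a subsequence. Then along this subsequence the pair
$\big((T_n/a_n,\nu),(T^\epsilon_n/a_n,\nu)\big)$ converges to two independent
copies of the limit.
\end{enumerate}
\end{maintheorem}

The bound in Part~\eqref{it:lip} does not depend on the volume, so for fixed
$\epsilon$ it applies at every diverging scale $a$. Since no weight is resampled,
with high probability, when $\epsilon\ll n^{-d}$, the noise threshold for
macroscopic observables lies between two powers of $n$. We do not determine it:
our exponent $c$ is small, and one expects the true threshold to be the width of
the critical window. Nor do we treat free or periodic boundary conditions.

The covariance $\stab_\epsilon(f)$ is the variance of the conditional expectation
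of $f$ given the weights that the noise leaves alone, their \emph{common core}. By
an inequality of Schramm and Steif, this variance is small if $f$ can be computed
while reading each weight with small probability. We read the weights by invasion,
and so must show that a distant vertex is unlikely to be invaded.

This reduces to showing that the invasion soon stops using edges whose weight is
much above the percolation threshold $p_c$. Qualitatively, this goes back to
Chayes, Chayes and Newman~\cite{CCN85}, in combination with the slab theorem of
Grimmett and Marstrand~\cite{GM90}. The quantitative slab theorem of~\cite{DKT21}
controls the level $p_c+t$ at scale $\exp(Ct^{-2})$, which is too weak for a
polynomial rate. We avoid slabs and show directly that a polynomial scale suffices
(Proposition~\ref{prop:drop}). The one deep input is the polynomial decay of the
critical one-arm probability, which for $3\leq d\leq10$ was established only in the
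recent preprint of Feng~\cite{Feng26}.

Section~\ref{sec:core} relates the common core to explorations, and
Section~\ref{sec:invasion} contains the estimates on invasion percolation.
Theorems~\ref{thm:1} and~\ref{thm:2} are deduced in Sections~\ref{sec:thm1}
and~\ref{sec:thm2}. Throughout, $c$ and $C$ are positive constants that depend
only on $d$ and may change from line to line.

\section{The common core and explorations}\label{sec:core}

Let $\cC$ be the $\sigma$-field generated by the set of resampled edges and the
weights of all other edges. Given $\cC$, the vectors $U$ and $U^\epsilon$ are
independent and identically distributed. This gives the following identity, whose
Bernoulli version is the starting point of Lubetzky and Peled~\cite[\S2]{LP22}.

\begin{observation}\label{obs:core}
For square-integrable $F$ and $F'$,
\[ \cov\big(F(U),F'(U^\epsilon)\big)
   =\cov\big(\E[F(U)\mid\cC],\,\E[F'(U)\mid\cC]\big)\,.\]
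In particular, $\stab_\epsilon(F)^{1/2}$ is a seminorm bounded by $\|F\|_2$, and
\[ \big|\cov\big(F(U),F'(U^\epsilon)\big)\big|^2
   \leq\stab_\epsilon(F)\stab_\epsilon(F')\,.\]
\end{observation}

For the rest of this section the set $E$ of edges is finite. A bounded function
$F$ of $(U_e)_{e\in E}$ has the orthogonal Hoeffding decomposition
$F=\sum_{A\subseteq E}F_A$, where $F_A$ depends only on $U_A=(U_e)_{e\in A}$ and
integrates to zero in each of these variables (see~\cite[\S8.3]{OD14}).
Conditioning on $\cC$ retains exactly the terms for which no edge of $A$ is
resampled. Hence
\begin{equation}\label{eq:spectral}
\stab_\epsilon(F)=\sum_{A\neq\emptyset}(1-\epsilon)^{|A|}\|F_A\|_2^2\,.
\end{equation}
Similarly, $\E[F\mid U_B]=\sum_{A\subseteq B}F_A$ for every $B\subseteq E$.

An \emph{exploration} reads weights one at a time. Which edge it reads next, and
whether it stops, may depend on the weights read so far and on a random seed
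$\xi$ independent of $U$. Let $J$ be the set of edges that it reads, and let
$\cT=\sigma(\xi,J,U_J)$. Given $\cT$, the weights outside $J$ are i.i.d.\ uniform.

The next lemma is the inequality of Schramm and Steif~\cite[Thm.~1.8]{SS10}. We
repeat their argument, since we need it for continuous inputs and for a subset of
the coordinates.

\begin{lemma}\label{lem:SS}
Let $f$ be $\cT$-measurable with $|f|\leq1$, and let $F=\E[f\mid U]$. Suppose that
$\P(e\in J)\leq\delta$ for all $e$ in a set $E'\subseteq E$. Then for every
$j\geq1$,
\[ \sum_{A\subseteq E',\,|A|=j}\|F_A\|_2^2\leq j\delta\,.\]
In particular, if $E'=E$ then $\stab_\epsilon(F)\leq\delta\epsilon^{-2}$.
\end{lemma}

\begin{proof}
Let $g$ be the sum of $F_A$ over the sets $A\subseteq E'$ of size $j$. Then
\[ \|g\|_2^2=\E[Fg]=\E[fg]\leq\big\|\E[g\mid\cT]\big\|_2\,.\]
Given $\cT$, view $g$ as a function of the unread weights. A term $F_A$ with
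$A\cap J\neq\emptyset$ involves fewer than $j$ of them, so it is orthogonal to all
the terms with $A\cap J=\emptyset$. Thus $\var(g\mid\cT)$ is at least the sum of
$\|F_A\|_2^2$ over the latter terms, and
\[ \big\|\E[g\mid\cT]\big\|_2^2=\|g\|_2^2-\E\var(g\mid\cT)
 \leq\sum_{A\subseteq E',\,|A|=j}\|F_A\|_2^2\,\P(A\cap J\neq\emptyset)
 \leq j\delta\|g\|_2^2\,.\]
The two displays give the first claim. The second follows
from~\eqref{eq:spectral} and $\sum_{j}j(1-\epsilon)^j\leq\epsilon^{-2}$.
\end{proof}

An invasion always reads the edges at its starting point. To allow for this, we
condition on the weights in a neighborhood of that point, and choose the
neighborhood so that the shell around it contributes little.

\begin{lemma}\label{lem:shell}
Let $F$, with $|F|\leq1$, be determined by an exploration without a seed. Let
$B_1\subseteq\cdots\subseteq B_{M+1}\subseteq B\subseteq E$, and suppose that
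\begin{equation}\label{eq:shell-hyp}
\E\Big[\max_{e\notin B_{i+1}}\P(e\in J\mid U_{B_i})\Big]\leq\delta
\qquad\text{for } i=1,\ldots,M\,.
\end{equation}
Then
\[ 0\leq\stab_\epsilon(F)-\stab_\epsilon\big(\E[F\mid U_B]\big)
   \leq\frac{\delta}{\epsilon^2}+\frac1{\epsilon M}\,.\]
\end{lemma}

\begin{proof}
Write $w(A)=(1-\epsilon)^{|A|}\|F_A\|_2^2$. By~\eqref{eq:spectral}, the difference
in question equals $\sum_{A\not\subseteq B}w(A)$. A set $A$ meets at most $|A|$ of
the $M$ disjoint shells $B_{i+1}\setminus B_i$, and
\[ \sum_A|A|\,w(A)\leq\sup_j j(1-\epsilon)^j\leq 1/\epsilon\,.\]
We may therefore fix $i$ such that the sets meeting $B_{i+1}\setminus B_i$ have
total weight at most $1/(\epsilon M)$.

Each remaining set $A\not\subseteq B$ has the form $A'\cup A''$, with
$A'\subseteq B_i$ and $\emptyset\neq A''\subseteq E':=E\setminus B_{i+1}$. Freeze
$U_{B_i}=u$, and let $F^u$ be the resulting function of the other weights. Its
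Hoeffding components are $(F^u)_{A''}=\sum_{A'\subseteq B_i}F_{A'\cup A''}(u,\cdot)$.
Apply Lemma~\ref{lem:SS} to $F^u$ and average over $u$. By orthogonality
and~\eqref{eq:shell-hyp},
\[ \sum_{A''\subseteq E',\,|A''|=j}\ \sum_{A'\subseteq B_i}
   \|F_{A'\cup A''}\|_2^2\leq j\delta\,.\]
Since $|A|\geq|A''|$, the remaining sets have total weight at most
$\sum_j(1-\epsilon)^jj\delta\leq\delta\epsilon^{-2}$.
\end{proof}

\section{Invasion percolation just above criticality}\label{sec:invasion}

An edge is \emph{$p$-open} if $U_e\leq p$, and a \emph{$p$-cluster} is a component
of the graph of $p$-open edges. In the notation $\P_p(\cdot\conn\cdot)$,
connections use $p$-open edges. Let $\partial\Lambda_r$ be the set of vertices of
norm $r$, and let $\pi(r)=\P_{p_c}(0\conn\partial\Lambda_r)$. Besides Russo's
formula and the van den Berg--Kesten (BK) inequality, for which
see~\cite[Ch.~2]{Gri99}, we use the following two results.

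\begin{theorem}[{\cite[Thm.~11.89]{Gri99} for $d=2$; \cite{Feng26} for
$d\geq3$}]\label{thm:arm}
There is $\alpha=\alpha(d)\in(0,1]$ such that $\pi(r)\leq Cr^{-\alpha}$ for all
$r\geq1$.
\end{theorem}

For a finite set $D\subset\Z^d$, let $\Delta D$ be the set of pairs $(x,y)$ of
neighbors with $x\in D$ and $y\notin D$.

\begin{theorem}[{Hammersley; see \cite{DCT16}}]\label{thm:phi}
For every finite $D\subset\Z^d$ and every $z\in D$,
\[ \sum_{(x,y)\in\Delta D}\P_{p_c}(z\conn x\text{ in }D)\geq1\,.\]
\end{theorem}

Set $\gamma=\alpha/2$. We first replace the vertex $z$ by a connected set. The
point is that well-separated vertices contribute almost additively to this sum,
whatever the shape of $D$.

\begin{lemma}\label{lem:additive}
Let $K\subseteq D\subset\Z^d$ be finite sets, where $K$ is connected and has
diameter at least $r\geq1$. Then
\[ \sum_{(x,y)\in\Delta D}\P_{p_c}(K\conn x\text{ in }D)\geq cr^\gamma\,.\]
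\end{lemma}

\begin{proof}
Let $L=\lfloor\sqrt r\rfloor$ and $m=\lceil c_0r^\gamma\rceil$. By
Theorem~\ref{thm:arm}, we may choose $c_0=c_0(d)>0$ so small that
\[ m-1\leq r/(2L)\qquad\text{and}\qquad(m-1)\pi(L)\leq\tfrac12\,.\]
The projection of $K$ on some axis is an interval of length at least $r$. So $K$
contains points $z_1,\ldots,z_m$ at mutual distances at least $2L$. Fix $x\in D$,
let $Q_i$ be the event that $z_i\conn x$ in $D$ at level $p_c$, and let
$q_i=\P(Q_i)$. We claim that
\begin{equation}\label{eq:tripod}
\P(Q_i\cap Q_j)\leq\pi(L)(q_i+q_j)\qquad\text{for } i\neq j\,.
\end{equation}
On $Q_i\cap Q_j$, take an open self-avoiding path in $D$ from $z_i$ to $x$. Follow
an open self-avoiding path in $D$ from $z_j$ until it first meets the first path,
say at $w$. This produces three edge-disjoint open paths, possibly trivial, from
$w$ to $z_i$, $z_j$ and $x$. At least one of $z_i,z_j$ is at distance $L$ or more
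from $w$. If it is $z_j$, then $Q_i$ occurs disjointly from the event that $z_j$
is connected to distance $L$, and symmetrically if it is $z_i$. The BK inequality
gives~\eqref{eq:tripod}.

By the Bonferroni inequality and~\eqref{eq:tripod},
\[ \P_{p_c}(K\conn x\text{ in }D)\geq\big(1-(m-1)\pi(L)\big)\sum_iq_i
   \geq\tfrac12\sum_iq_i\,.\]
Summing over $(x,y)\in\Delta D$ and applying Theorem~\ref{thm:phi} to each $z_i$
gives the lower bound $m/2$.
\end{proof}

The differential inequality of Duminil-Copin and Tassion~\cite{DCT16} converts
this into a bound above $p_c$.

\begin{lemma}\label{lem:fixed}
If $K$ is finite, connected and of diameter at least $r\geq1$, then for all
$p\in[p_c,1)$,
\[ \P_p(K\nconn\infty)\leq\exp\big(-c(p-p_c)r^\gamma\big)\,.\]
\end{lemma}

\begin{proof}
Take $N$ with $K\subseteq\Lambda_{N-1}$, and let $\cD$ be the set of vertices of
$\Lambda_N$ that are not connected to $\partial\Lambda_N$. The event
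$K\nconn\partial\Lambda_N$ says that $K\subseteq\cD$. On this event, the pivotal
edges are the pairs $(x,y)\in\Delta\cD$ such that $K\conn x$ in $\cD$. The event
$\{\cD=D\}$ is independent of the edges with both endpoints in $D$. So Russo's
formula gives
\[ -\frac{d}{dp}\P_p(K\nconn\partial\Lambda_N)
 =\frac1{1-p}\sum_{D\supseteq K}\P_p(\cD=D)
  \sum_{(x,y)\in\Delta D}\P_p(K\conn x\text{ in }D)\,.\]
For $p\geq p_c$, monotonicity and Lemma~\ref{lem:additive} show that the
right-hand side is at least $cr^\gamma\,\P_p(K\nconn\partial\Lambda_N)$. Integrate
from $p_c$ and let $N\to\infty$.
\end{proof}

We pass from fixed sets to clusters by sprinkling, as in~\cite{GM90}. The variable
$Z$ below counts the ``touches'' of a set, which are also central to the proof of
supercritical sharpness in~\cite{DERST26}.

\begin{lemma}\label{lem:sprinkle}
Let $0<t\leq(1-p_c)/2$, $r\geq1$ and $v\in\Z^d$. The probability that the
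$(p_c+t)$-cluster of $v$ has diameter at least $r$, while the $(p_c+2t)$-cluster of
$v$ is finite, is at most $\exp(-ct^2r^\gamma)$.
\end{lemma}

\begin{proof}
Let $p=p_c+t$, and fix a finite connected $K\ni v$ of diameter at least $r$. Let
$Z$ be the number of pairs $(x,y)\in\Delta K$ such that $y$ starts an infinite
$p$-open path avoiding $K$. Then $Z$ depends only on edges with no endpoint in
$K$. Considering the last visit of an infinite path to $K$, we see that
\[ \P_p(K\nconn\infty)=\E(1-p)^Z\,.\]

Now condition on the $p$-cluster of $v$ being $K$. The law of $Z$ is unchanged,
and the edges of $\Delta K$ have i.i.d.\ weights that are uniform in $(p,1]$ and
independent of $Z$. If one of the $Z$ edges has weight at most $p+t$, then the
$(p+t)$-cluster of $v$ is infinite. Hence this cluster is finite with conditional
probability at most $\E(1-t)^Z$.

Let $s=\log(1-t)/\log(1-p)$. Then $ct\leq s\leq1$, because
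$t\leq p\leq(1+p_c)/2$. Jensen's inequality and Lemma~\ref{lem:fixed} give
\[ \E(1-t)^Z=\E\big((1-p)^Z\big)^s\leq\P_p(K\nconn\infty)^s
   \leq\exp(-ct^2r^\gamma)\,.\qedhere\]
\end{proof}

It remains to show that the invasion finds a large cluster. As in~\cite{CCN85}, we
use the unexplored territory that it meets whenever it reaches a new radius.

\begin{lemma}\label{lem:fresh}
Let $r\geq1$ and $R\geq 2r+1$ be integers. With probability at least
$1-\exp(-cR/r^d)$, the invasion from $0$ reaches a vertex whose $p_c$-cluster has
diameter at least $r$ before it exits $\Lambda_R$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:phi}, applied to $\Lambda_r$, gives a vertex
$x^*\in\partial\Lambda_r$ with
\[ \P_{p_c}(0\conn x^*\text{ in }\Lambda_r)\geq q:=\frac{1}{2d(2r+1)^{d-1}}\,.\]
By symmetry, every face of $\Lambda_r$ contains such a vertex.

Let $\ell=2r+1$. For $j\geq1$, let $v_j$ be the first invaded vertex of norm
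$j\ell$, and let $\cF_j$ be generated by the weights of the edges with an endpoint
in $\Lambda_{j\ell-1}$. Then $v_j$ is $\cF_j$-measurable. Choose a face of
$\Lambda_{j\ell}$ that contains $v_j$, and choose $x^*$ as above on the face of
$\Lambda_r$ with the opposite outer normal. The box $v_j-x^*+\Lambda_r$ is
contained in $\Lambda_{(j+1)\ell-1}\setminus\Lambda_{j\ell-1}$.

Let $W_j$ be the event that $v_j$ is joined to the center of this box by a
$p_c$-open path inside it. Then $W_j\in\cF_{j+1}$ and $\P(W_j\mid\cF_j)\geq q$. So
the probability that no $W_j$ with $j\leq R/\ell$ occurs is at most
$(1-q)^{\lfloor R/\ell\rfloor}\leq\exp(-cR/r^d)$. On $W_j$, the $p_c$-cluster of
$v_j$ has diameter at least $r$.
\end{proof}

Put $\sigma=\gamma/(5(d+1))$. For $x\in\Z^d$ and an integer $R\geq1$, let
$\cB(x,R)$ be the event that some vertex of $I_\infty(x)$ is \emph{not} joined to
$x+\Lambda_R$ by a $(p_c+R^{-\sigma})$-open path.

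\begin{proposition}\label{prop:drop}
For all $x$ and $R$ we have $\P(\cB(x,R))\leq C\exp(-R^\sigma)$.
\end{proposition}

\begin{proof}
We may assume that $x=0$ and that $R$ is large. Let
$r=\lfloor R^{1/(d+1)}\rfloor$ and $t=r^{-\gamma/4}$, so that
$2t\leq R^{-\sigma}$. Apply Lemma~\ref{lem:fresh}, and apply
Lemma~\ref{lem:sprinkle} to every $v\in\Lambda_R$. Outside an event of probability
\[ \exp(-cr)+|\Lambda_R|\exp(-cr^{\gamma/2})\leq C\exp(-R^\sigma)\,,\]
the invasion reaches an infinite $(p_c+2t)$-cluster while it is still contained in
$\Lambda_R$. From then on, some $(p_c+2t)$-open edge always leaves the invaded
set, so all edges invaded later are $(p_c+2t)$-open. Every vertex invaded later is
joined to $\Lambda_R$ by such edges.
\end{proof}

Let $\kappa=\lceil R^{\sigma/(d+1)}\rceil\leq R$, and let $\cA(v,R)$ be the event
that $v$ is joined to $v+\partial\Lambda_\kappa$ by a $(p_c+R^{-\sigma})$-open
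path. This event depends only on the edges inside $v+\Lambda_R$. If it occurs, then
either there is such a path that is $p_c$-open, or some edge of $v+\Lambda_\kappa$
has weight in $(p_c,p_c+R^{-\sigma}]$. Hence, with $\beta=\alpha\sigma/(d+1)$,
\begin{equation}\label{eq:arm}
\P(\cA(v,R))\leq\pi(\kappa)+C\kappa^dR^{-\sigma}\leq CR^{-\beta}\,.
\end{equation}
Moreover, the definitions give
\begin{equation}\label{eq:far}
\{v\in I_\infty(x)\}\subseteq\cA(v,R)\cup\cB(x,R')
\qquad\text{whenever } R\leq R'\leq\|v-x\|/2\,.
\end{equation}
Indeed, off $\cB(x,R')$ an invaded vertex $v$ is joined to $x+\Lambda_{R'}$, which
is at distance at least $R$ from $v$, by a $(p_c+R^{-\sigma})$-open path.

\begin{corollary}\label{cor:sparse}
Let $S\subseteq\Z^d$ be a random set, independent of $U$, with $\P(x\in S)\leq h$
for all $x$. Then for every $v$,
\[ \P\Big(v\in\bigcup_{x\in S}I_\infty(x)\Big)\leq Ch^{\beta/(d+1)}\,.\]
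\end{corollary}

\begin{proof}
We may assume that $0<h\leq1$. Let $R=\lceil h^{-1/(d+1)}\rceil$.
By~\eqref{eq:far}, the probability is at most
\[ h|\Lambda_{2R}|+\P(\cA(v,R))
  +\sum_{x:\|x-v\|>2R}\P\big(\cB(x,\lfloor\|x-v\|/2\rfloor)\big)\,.\]
By~\eqref{eq:arm} and Proposition~\ref{prop:drop}, this is at most
$C(hR^d+R^{-\beta})\leq Ch^{\beta/(d+1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:thm1}

For $n<\infty$ and $S\subseteq V_n$, the \emph{exploration from $S$} grows the
trees $I_n(x)$, $x\in S$, one after another. At each step it reads the unread
weights of the edges that leave the current tree. It determines these trees and
their weights, and
\begin{equation}\label{eq:read}
\text{every edge of $J$ has an endpoint in }\bigcup_{x\in S}I_\infty(x)\,.
\end{equation}

\subsection{Localization: proof of Theorem~\ref{thm:1}, Part~(\ref{it:junta})}
First let $n<\infty$, and let $E$ be the edge set of $G_n$. Write $B(s)$ for the
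set of edges of $E$ with an endpoint within distance $s$ of $S$. Set
\[ R=\lfloor\sqrt\rho\rfloor\,,\qquad M=\lfloor\rho/(2R)\rfloor-1\,,\qquad
   B_i=B(2iR)\,.\]
Then $B_{M+1}\subseteq B(\rho)$. For $\rho\geq64$ we have $M\geq\sqrt\rho/4$. For
smaller $\rho$ the claim follows from~\eqref{eq:spectral} by enlarging $C$.

Let $1\leq i\leq M$ and $e\notin B_{i+1}$. Each endpoint $v$ of $e$ is at distance
more than $2iR+2R$ from $S$. So the edges inside $v+\Lambda_R$ are not in $B_i$,
and $\cA(v,R)$ is independent of $U_{B_i}$. By~\eqref{eq:read},~\eqref{eq:far} with
$R'=R$, and~\eqref{eq:arm},
\[ \P(e\in J\mid U_{B_i})\leq CR^{-\beta}
   +\sum_{x\in S}\P\big(\cB(x,R)\mid U_{B_i}\big)\,.\]
The right-hand side does not depend on $e$, and by Proposition~\ref{prop:drop} its
expectation is at most $CkR^{-\beta}$. Lemma~\ref{lem:shell} now gives
\[ 0\leq\stab_\epsilon(f)-\stab_\epsilon(f^\rho)
  \leq\frac{CkR^{-\beta}}{\epsilon^2}+\frac{4}{\epsilon\sqrt\rho}
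  \leq Ck\,\epsilon^{-2}\rho^{-\beta/2}\,.\]

For $n=\infty$, let $f_m$ be the conditional expectation of $f$ given the weighted
trees $(I_m(x))_{x\in S}$, where $m$ is large enough that $S\subseteq V_m$. Then
$|f_m|\leq1$, so the bound just proved applies to $f_m$. The corresponding
$\sigma$-fields increase with $m$, and together they generate the weighted trees
$(I_\infty(x))_{x\in S}$. Hence $f_m\to f$ and $f_m^\rho\to f^\rho$ in $L^2$. By
Observation~\ref{obs:core}, the bound passes to the limit.
\qed

\subsection{The criterion: proof of Theorem~\ref{thm:1}, Part~(\ref{it:iff})}
The function $f_j^\rho$ depends on at most $N=2dk(2\rho+1)^d$ weights.
So~\eqref{eq:spectral} and Part~\eqref{it:junta} give
\[ (1-\epsilon)^N\var(f_j^\rho)\leq\stab_\epsilon(f_j)
   \leq\var(f_j^\rho)+Ck\,\epsilon^{-2}\rho^{-c}\,.\]
The left inequality shows that the condition is necessary. For sufficiency, let
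$j\to\infty$ and then $\rho\to\infty$ in the right inequality.
\qed

\section{Proof of Theorem~\ref{thm:2}}\label{sec:thm2}

\subsection{Lipschitz observables: proof of Theorem~\ref{thm:2},
Part~(\ref{it:lip})}
We approximate $T_n$ by the subtree spanned by a sparse random set. This set has
two parts: a grid, which meets every long branch, and an independent sample, which
estimates the measure.

Let $h=a^{-1/(2d)}$ and $L=\lceil1/h\rceil$. Let $S_0$ contain each vertex of $V_n$
independently with probability $h$. Let $z$ be uniform in $\{0,\ldots,L-1\}^d$, and
put
\[ S_1=\{x\in V_n:\ x_i\equiv z_i \ (\mathrm{mod}\ L)\text{ for some }i\}\,,
   \qquad S=S_0\cup S_1\,.\]
The seed $\xi=(S_0,z)$ is independent of $U$, and $\P(x\in S)\leq(d+1)h$ for every
$x$. Let $H$ be the smallest subtree of $T_n$ containing $S\cup\{\partial\}$. Let
$\mu$ be the uniform measure on $S_0$, or the point mass at $\partial$ if $S_0$ is
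empty.

The variable $f=\Phi(H,\mu)$ is determined by the seed and the exploration from
$S$. Let $F=\E[f\mid U]$. By~\eqref{eq:read}, Corollary~\ref{cor:sparse} and
Lemma~\ref{lem:SS},
\begin{equation}\label{eq:stabF}
\stab_\epsilon(F)\leq C\epsilon^{-2}h^{\beta/(d+1)}\,.
\end{equation}

\begin{lemma}\label{lem:approx}
We have $\E|\Phi(T_n,\nu)-f|\leq Ca^{-1/8}$.
\end{lemma}

\begin{proof}
After the vertices of $H$ are deleted from $T_n$, each remaining component is a
connected subset of $V_n\setminus S_1$, and so has fewer than $L^d$ vertices. Every
vertex is therefore within tree distance $L^d\leq2^d\sqrt a$ of $H$.

To compare the measures, let $b=\lceil\sqrt a\rceil$ and partition the vertices of
$T_n$ into cells as follows. Root the tree at $\partial$, and count each vertex
among its own descendants. As long as some vertex other than $\partial$ has at
least $b$ remaining descendants, choose such a vertex farthest from the root, and
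remove it and its remaining descendants as one cell. Whatever is left at the end is
the last cell. There are at most $|V_n|/b+1$ cells. Each has tree diameter at most
$2b$, since within a cell every child of the top vertex has fewer than $b$
descendants.

Let $Y$ be the total variation distance between the measures that $\mu$ and $\nu$
induce on the set of cells. We claim that
\begin{equation}\label{eq:Y}
\E Y\leq\sqrt{2/(hb)}\,.
\end{equation}
If $|V_n|<b$, there is only one cell and $Y=0$. Otherwise, let $n_i$ and $N_i$ be
the numbers of vertices of $V_n$ and of $S_0$ in the $i$-th cell, and put
\[ Y'=\frac{1}{h|V_n|}\sum_i|N_i-hn_i|\,.\]
If $S_0$ is empty, then $Y\leq1=Y'$. If not, then by the triangle inequality
\[ 2Y=\sum_i\Big|\frac{N_i}{|S_0|}-\frac{n_i}{|V_n|}\Big|
   \leq\Big|1-\frac{|S_0|}{h|V_n|}\Big|+Y'\leq2Y'\,.\]
Given $U$, the variable $N_i$ is binomial with parameters $n_i$ and $h$, so
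$\E[|N_i-hn_i|\mid U]\leq\sqrt{hn_i}$. There are at most $2|V_n|/b$ cells,
and~\eqref{eq:Y} follows by Cauchy--Schwarz.

The measures $\mu$ and $\nu$ can be coupled so that the two samples fall in the
same cell with probability $1-Y$. Thus conditions (a) and (b) hold with
$\eta=Y+Ca^{-1/2}$, and $|\Phi(T_n,\nu)-f|\leq\eta$. Since $hb\geq a^{1/4}$, the
lemma follows from~\eqref{eq:Y}.
\end{proof}

By Jensen's inequality, the bound $|\Phi|\leq1$ and Lemma~\ref{lem:approx},
\[ \|\Phi(T_n,\nu)-F\|_2^2\leq2\,\E|\Phi(T_n,\nu)-f|\leq Ca^{-1/8}\,.\]
Together with Observation~\ref{obs:core} and~\eqref{eq:stabF}, this yields
\[ \stab_\epsilon\big(\Phi(T_n,\nu)\big)
   \leq2\stab_\epsilon(F)+Ca^{-1/8}\leq C\epsilon^{-2}a^{-c}\,,\]
which is Part~\eqref{it:lip}.
\qed

\subsection{Independence in the limit: proof of Theorem~\ref{thm:2},
Part~(\ref{it:ghp})}
We work along the given subsequence, and write $\mathsf M_n=(T_n/a_n,\nu)$ and
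$\mathsf M_n^\epsilon=(T_n^\epsilon/a_n,\nu)$. The path in $T_n$ from $0$ to
$\partial$ has at least $n$ edges, while the diameters of the spaces $\mathsf M_n$
are tight. Hence $\liminf a_n/n>0$, and, with $c$ as in Part~\eqref{it:lip},
\[ \epsilon^{-2}a_n^{-c}=O(n^{-c/3})\,.\]

Let $\psi_1$ and $\psi_2$ be bounded by $1$ and $1$-Lipschitz for the GHP distance.
Conditions (a) and (b) bound the Hausdorff and Prokhorov distances between
$(H/a_n,\mu)$ and $(T/a_n,\nu)$ by $\eta$ each. So $\frac12\psi_1$ and
$\frac12\psi_2$ define $a_n$-Lipschitz observables. Part~\eqref{it:lip} and
Observation~\ref{obs:core} then give
\[ \cov\big(\psi_1(\mathsf M_n),\psi_2(\mathsf M_n^\epsilon)\big)\to0\,.\]
The pairs $(\mathsf M_n,\mathsf M_n^\epsilon)$ are tight, since both marginals
converge to the same law. Products of bounded Lipschitz functions determine
probability measures on a product of two Polish spaces. Every limit point of the
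joint laws is therefore the product of the limit law with itself.
\qed

\end{document}
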